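\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[T1]{fontenc}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ddc}{{\rm dd^c}}
\newcommand{\dc}{{\rm d^c}}
\newcommand{\dd}{{\rm d}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
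\newcommand{\oN}{\mathcal{N}}
\newcommand{\oD}{\mathcal{D}}
\newcommand{\oZ}{\mathcal{Z}}
\newcommand{\Tc}{\mathscr{T}}
\newcommand{\bT}{\mathbf{T}}

\title{Gaussian fluctuations of beta-ensembles\\ on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random configurations on a projective manifold $X$ of any dimension whose density is a fixed power $\beta$ of the Vandermonde determinant of $H^0(X,L^n)$. We show that their fluctuations are described by the Gaussian free field. This holds for all $0<\beta\leq 2$ when the weight is positively curved. In the bulk of an arbitrary weighted subset, it holds for $\beta$ in an explicit interval ending at $2$, and also for every $\beta>0$ and almost every weight, apart from a sparse set of degrees $n$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

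Throughout the article, $X$ is a connected projective manifold of dimension $d\geq1$, and $L$ is a holomorphic line bundle over $X$ with a smooth Hermitian metric $h$ such that $\omega:=c_1(L,h)$ is a K\"ahler form. As in \cite{wu}, a \textit{weighted subset} $(K,\phi,\mu)$ consists of a compact set $K\subset X$, a continuous function $\phi:X\to\R$ and a probability measure $\mu$ carried by $K$. We put $\omega_\phi:=\omega+\ddc\phi$ and measure sections of $L^n$ by $|s|_{n\phi}:=|s|_he^{-n\phi}$.

Let $S_n=(s_1,\dots,s_N)$ be a basis of $H^0(X,L^n)$, so that $N=N_n$ is of order $n^d$. The Vandermonde determinant $\det S_n:=\det(s_i(x_j))$ is a section of $(L^n)^{\boxtimes N}$ over $X^N$. For a fixed $\beta>0$, the \textit{beta-ensemble} of $(K,\phi,\mu)$ is the probability measure
$$\PP_n:={1\over Z_n}\,|\det S_n|_{n\phi}^\beta\,\mu^{\otimes N},\qquad Z_n:=\int_{X^N}|\det S_n|_{n\phi}^\beta\,\dd\mu^{\otimes N}.$$
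When $\beta=2$, the process is determinantal and $Z_n$ is inversely proportional to the volume of the unit ball of $H^0(X,L^n)$ for the $L^2(\mu,n\phi)$-norm. The limit $\beta\to\infty$ corresponds to Fekete configurations. We write $\E$ and $\Var$ for the expectation and the variance under $\PP_n$, and we study the \textit{linear statistics}
$$\oN(f):=f(x_1)+\cdots+f(x_N).$$

Consider the upper envelope
$$U_{K,\phi}:=\sup\big\{v:\ v\text{ is $\omega$-plurisubharmonic on }X,\ v\leq\phi\text{ on }K\big\}.$$
The \textit{bulk} $\Omega$ is the largest open subset of $X$ contained in $K$ on which $\phi$ is smooth, $\omega_\phi>0$, $U_{K,\phi}=\phi$, and $\mu$ is a smooth positive volume form. We assume that $\Omega\neq\varnothing$, and we make no further assumption on $(K,\phi,\mu)$ outside $\Omega$. For a real function $f$ with compact support in $\Omega$, set
$$Q(f):=\int_X\dd f\wedge\dc f\wedge{\omega_\phi^{d-1}\over(d-1)!},\qquad\sigma_n(f)^2:={n^{d-1}\over\beta}\,Q(f).$$
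Let $\Delta_n(f)$ be the total variation distance between the law of $\big(\oN(f)-\E\oN(f)\big)/\sigma_n(f)$ and the standard Gaussian law.

Test functions are allowed to live at any scale $0<r\leq1$. For a compact set $\Sigma\subset\Omega$ and $M\geq1$, denote by $\Tc(\Sigma,M,r)$ the set of smooth real functions $f$, supported in $\Sigma\cap\overline\B(a,r)$ for some $a\in\Sigma$, such that
$$|f|+r|\dd f|+r^2|\nabla\dd f|\leq M\qquad\text{and}\qquad Q(f)\geq M^{-1}r^{2d-2}.$$
Every non-constant $f\in\mathscr C^\infty_c(\Omega)$ belongs to such a class with $r=1$. We always write
$$R:=r\sqrt n\qquad\text{and}\qquad\kappa:=\min(1,\beta).$$
For $f\in\Tc(\Sigma,M,r)$, the number $\sigma_n(f)$ is comparable to $R^{d-1}$.

\medskip

For $\beta=2$, the leading term of $\log Z_n$ was found by Berman-Boucksom \cite{bb}. The speed of convergence was estimated by Dinh-Ma-Nguy\^en \cite{dmn}. On Riemann surfaces, Wu \cite{wu} obtained the error $O(N\log n)$ and pointed to beta-ensembles as a further direction. For general $\beta$, laws of large numbers and deviation bounds are given in \cite{ber-ldp,cmmo,dn}. Estimates of this kind do not see the fluctuations. An error $O(N\log n)$ in $\log Z_n$ locates $\oN(f)$ only within $n^{d-1/2}\sqrt{\log n}$, whereas the expected size of the fluctuations is $n^{(d-1)/2}$.

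At that scale, the Gaussian limit has been established in two situations. The first is $\beta=2$, by Rider-Vir\'ag \cite{rv} and Ameur-Hedenmalm-Makarov \cite{ahm} in the plane, and by Berman \cite{ber-bulk} in any dimension. The second is the planar Coulomb gas with arbitrary $\beta$, by Lebl\'e-Serfaty \cite{ls} and Bauerschmidt-Bourgade-Nikula-Yau \cite{bbny}. These proofs rely on the determinantal structure or on the pair interaction. When $d\geq2$ and $\beta\neq2$, neither is available. The study of this case was proposed in \cite{ber-bulk}, and to our knowledge even the order of the variance was not known. Our first theorem treats positively curved weights.

\begin{theorem}\label{thm1}
Assume that $0<\beta\leq2$ and $\Omega=X$, i.e., $K=X$, $\phi$ is smooth, $\omega_\phi>0$ and $\mu$ is a smooth positive volume form. For each $M$ there is $C>0$ such that, if $R\geq C$ and $f\in\Tc(X,M,r)$, then
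$$\Big|{\Var\oN(f)\over\sigma_n(f)^2}-1\Big|+\Delta_n(f)\leq CR^{-\kappa}.$$
Moreover, for every real $f\in W^{1,2}(X)$, the variable $n^{(1-d)/2}\big(\oN(f)-\E\oN(f)\big)$ converges in law to a centered Gaussian variable with variance $Q(f)/\beta$.
\end{theorem}

By linearity the convergence holds jointly in $f$. The limit field is thus a multiple of the Laplacian of the Gaussian free field of $(X,\omega_\phi)$, and it appears at every scale much larger than the particle spacing $n^{-1/2}$. The next result removes all global hypotheses, for a smaller range of $\beta$.

\begin{theorem}\label{thm2}
Let $(K,\phi,\mu)$ be any weighted subset and assume that ${2d\over d+1}<\beta\leq2$. For each compact $\Sigma\subset\Omega$ and each $M$ there is $C>0$ such that, if $R\geq C$ and $f\in\Tc(\Sigma,M,r)$, then
$$\Delta_n(f)\leq CR^{-(d+1-2d/\beta)}.$$
\end{theorem}

For the remaining values of $\beta$, including all $\beta>2$, the same conclusion holds for almost every weight. Put $\theta:=1$ if $\beta>1$ and $\theta:=\beta/2$ if $\beta\leq1$.

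\begin{theorem}\label{thm3}
Let $(K,\phi,\mu)$ be any weighted subset and let $\beta>0$. Let $f_1,\dots,f_m\in\mathscr C_c^\infty(\Omega)$ be real functions with linearly independent differentials, and put $\phi_t:=\phi+\sum t_if_i$ for $t\in\R^m$. Denote by $\Delta_{n,t}$ the supremum of $\Delta_n(f)$, computed for $(K,\phi_t,\mu)$, over all non-zero linear combinations $f$ of the $f_i$. There are $\delta_0,C>0$ such that for $0<\delta\leq\delta_0$ and $n\geq C$,
$${1\over(2\delta)^m}\int_{[-\delta,\delta]^m}\Delta_{n,t}^2\,\dd t\leq{C\over\delta\,n^\theta}.$$
For almost every $t\in[-\delta_0,\delta_0]^m$, we have $\Delta_{n,t}\to0$ as $n\to\infty$ outside a set of integers which has $O(T^{1-\theta}\log^2T)$ elements below $T$.
\end{theorem}

In particular, for $\beta>1$, a random perturbation of the weight of any size much larger than $1/n$ is enough, and only $O(\log^2T)$ degrees below $T$ are exceptional. We do not know whether the exceptional weights and degrees can be removed. For comparison, the central limit theorem of Serfaty \cite{ser} for Coulomb gases in $\R^3$ is conditional on the absence of a phase transition. We also do not treat test functions meeting the boundary of the bulk. Note that $\beta$ is fixed here, in contrast with the regime of \cite{ber-ke}, where it is of order $1/n$.

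The proofs use the following local law, valid for every $\beta$ and every weight. For Coulomb gases, laws of this type are proved in \cite{as}.

\begin{theorem}\label{thm4}
Let $(K,\phi,\mu)$ be any weighted subset and let $\beta>0$. For each compact $\Sigma\subset\Omega$ and each $M$ there is $C>0$ with the following property. If $R\geq C$, $a\in\Sigma$, and $g$ is a real Lipschitz function supported in $\Sigma\cap\overline\B(a,r)$ with $|g|+r|\dd g|\leq M$, then
$$\log\E\exp\Big|\oN(g)-{n^d\over d!}\int_Xg\,\omega_\phi^d\Big|\leq CR^{2d-\kappa}.$$
\end{theorem}

As an application of Theorem \ref{thm1}, we get an analogue of the strong Szeg\H o theorem for the growth of the $L^\beta$-norm of $\det S_n$.

\begin{corollary}\label{cor}
Under the hypotheses of Theorem \ref{thm1}, for every smooth real function $f$,
$$\log{\|\det S_n\|^\beta_{L^\beta(e^f\mu,n\phi)}\over\|\det S_n\|^\beta_{L^\beta(\mu,n\phi)}}=\E\oN(f)+{n^{d-1}\over2\beta}\,Q(f)+O\big(n^{d-1-\kappa/2}\big).$$
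\end{corollary}

Let us outline the method. The gradient of $f$ induces a complex vector field on $X^N$. Call $Y$ its divergence with respect to $\PP_n$. Since $\log|\det S_n|$ is locally plurisubharmonic, the second moment of $Y$ is bounded by a linear statistic, for every $\beta$. This gives the sharp lower bound for the variance. Stein's method, which was applied to log-gases on the line in \cite{llw}, then reduces the problem to showing that $\oN(f)+Y$ is almost constant. We do this in three ways.

For Theorem \ref{thm1}, we apply H\"ormander's estimate on $X^N$. This idea appears for the planar plasma in the work of Boursier-Lebl\'e \cite{bl}. See also \cite{ber-dev} for sub-Gaussian bounds on Riemann surfaces when $\beta\leq2$. In our setting the holomorphic ambiguity in the $\dbar$-equation disappears, because $\det S_n$ spans the alternating sections.

For Theorem \ref{thm2}, we write $\oN(f)+Y$ as the logarithmic derivative of a perturbed determinant. We control it using the log-concavity theorem of \cite{alov,bh}, which was recently applied to the Gaussian beta-ensemble by Zhang \cite{zhang}. The use of Lagrange sections is inspired by Lev and Ortega-Cerd\`a \cite{lo}.

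For Theorem \ref{thm3}, we use that the variance is the derivative of the mean with respect to the weight, a device familiar from spin glasses \cite{gg}. The lower bound then has to be almost an equality for most weights.

\medskip
\noindent\textbf{Notations:} We use $\dc:={i\over2\pi}(\dbar-\partial)$, so $\ddc={i\over\pi}\partial\dbar$. The distance $\dist$ is the one induced by $\omega$, rescaled so that $X$ has diameter $1$, and $\B(a,r)$ is the corresponding ball. The norm of a section without subscript is $|\cdot|_{n\phi}$. Repeated coordinate indices $p,q$ are summed. The degree $n$ is always assumed large, and the positive constants $c,C$ may change from line to line.

\section{Bulk and Bergman projection}\label{sec2}

\subsection{Upper envelope}

We use the regularized maximum $\max_\vep$ of \cite[I.5.18]{dem-book}. It is smooth and non-decreasing, lies between $\max$ and $\max+\vep$, and preserves strict and non-strict $\omega$-plurisubharmonicity. It equals the usual maximum of two numbers which differ by at least $2\vep$.

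\begin{lemma}\label{lem-psi}
For every compact $\Sigma'\subset\Omega$, there is a smooth function $\psi$ on $X$ such that $\omega_\psi>0$, $\psi\leq\phi$ on $K$, and $\psi=\phi$ near $\Sigma'$.
\end{lemma}

\begin{proof}
Take an open set $W$ with $\Sigma'\subset W\Subset\Omega$, and a smooth $\eta:X\to[0,1]$ equal to $0$ near $\Sigma'$ and to $1$ near $X\setminus W$. Fix $\vep>0$ such that $\omega_\phi-10\vep\,\ddc\eta>0$ on $\overline W$.

For $x\in\overline W$, there is an $\omega$-plurisubharmonic function $v$ with $v\leq\phi$ on $K$ and $v(x)>\phi(x)-\vep$. By \cite{bk}, $v$ is a decreasing limit of smooth $\omega$-plurisubharmonic functions. By compactness, one of them is smaller than $\phi+\vep$ on $K$, and it is larger than $\phi-\vep$ near $x$. Cover $\overline W$ by finitely many such neighborhoods. Take a regularized maximum of the corresponding functions with a very small parameter, multiply it by a constant slightly less than $1$, and subtract $5\vep$. We get a smooth function $u$ with
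$$\omega_u>0,\qquad u\leq\phi-3\vep\ \text{ on }K,\qquad u\geq\phi-7\vep\ \text{ on }\overline W.$$

Define $\psi:=\max_\vep(\phi-10\vep\eta,u)$ on $W$ and $\psi:=u$ elsewhere. The two formulas agree near $\partial W$. Near $\Sigma'$ we have $\psi=\phi$, and on $W$ we have $\psi\leq\max_\vep(\phi,\phi-3\vep)=\phi$.
\end{proof}

From now on we fix a compact set $\Sigma\subset\Omega$ and a function $\chi\in\mathscr C_c^\infty(\Omega)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\Sigma$. Let $\Sigma'$ be its support, let $\psi$ be given by Lemma \ref{lem-psi}, and let $\Omega'\Subset\Omega$ be a neighborhood of $\Sigma'$ on which $\psi=\phi$. When $\Omega=X$, we take $\Sigma=X$ and $\psi=\phi$.

The rest of the article uses the bulk only through these data. For fixed $\beta,M,\Sigma,\chi,\Omega'$, all constants are uniform as long as $\psi$ stays bounded in $\mathscr C^\infty(X)$, $\omega_\psi$ stays bounded from below, and the logarithm of the density of $\mu$ stays bounded in $\mathscr C^2(\Omega')$.

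\subsection{Bergman projection}

Recall the H\"ormander-Demailly estimate \cite{dem}. Consider a projective manifold with a K\"ahler metric $(g_{p\bar q})$, a smooth volume form $\nu$ with local density $\varrho$, and a line bundle with a possibly singular metric $|\cdot|^2e^{-\Psi}$. Suppose that $((\Psi-\log\varrho)_{p\bar q})\geq\lambda(g_{p\bar q})$ in the sense of currents, where $\lambda>0$. Then every $\dbar$-closed square-integrable $(0,1)$-form $\alpha$ with values in the bundle is equal to $\dbar u$ for some $u$ with
\begin{equation}\label{hormander}
\int|u|^2e^{-\Psi}\,\dd\nu\leq{1\over\lambda}\int|\alpha|_g^2\,e^{-\Psi}\,\dd\nu.
\end{equation}

Put $\nu_\psi:=\omega_\psi^d/d!$ and let $P_n$ be the orthogonal projection onto $H^0(X,L^n)$ in $L^2(\nu_\psi,n\psi)$. For an orthonormal basis $(e_i)$, the Bergman function $\rho_n:=\sum|e_i|^2_{n\psi}$ satisfies $\rho_n=n^d+O(n^{d-1})$, uniformly in $\psi$ as above \cite[Theorem 4.1.1]{mm}. So the Toeplitz operator $T_gs:=P_n(gs)$ on $H^0(X,L^n)$ satisfies
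\begin{equation}\label{trace}
\Tr T_g=\int g\rho_n\,\dd\nu_\psi=n^d\int g\,\dd\nu_\psi+O\Big(n^{d-1}\int|g|\,\dd\nu_\psi\Big).
\end{equation}
The following estimate is of a standard type, see \cite{bc,delin}.

\begin{lemma}\label{lem-agmon}
There are $c_0,C>0$ such that for every Lipschitz section $v$ of $L^n$ and $x\in X$,
$$|v-P_nv|_{n\psi}(x)\leq Cn^{-1/2}\sup_{y\in X}e^{-c_0\sqrt n\dist(x,y)}\,|\dbar v(y)|_{n\psi}.$$
\end{lemma}

\begin{proof}
In this proof, all norms are taken for $n\psi$ and all integrals for $\nu_\psi$. Let $u:=v-P_nv$. Fix a smooth embedding $\iota$ of $X$ in a Euclidean space, and put
$$\tau(y):=-\vep\big(1+n|\iota(y)-\iota(x)|^2\big)^{1/2}.$$
Then $|\dd\tau|\leq C\vep\sqrt n$ and $|\ddc\tau|\leq C\vep n$. The section $ue^\tau$ is orthogonal to $H^0(X,L^n)$ for the scalar product with the extra weight $e^{-\tau}$. It is therefore the minimal solution of its $\dbar$-equation, and for $\vep$ small \eqref{hormander} gives
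$$\int|u|^2e^\tau\leq{C\over n}\int|\dbar v+u\,\dbar\tau|^2e^\tau.$$
Fix $\vep$ so small that the term $u\,\dbar\tau$ is absorbed in the left-hand side. With $b:=\sup|\dbar v|e^{\tau/4}$, we obtain $\int|u|^2e^\tau\leq Cn^{-1}b^2\int e^{\tau/2}\leq Cn^{-d-1}b^2$.

On $\B:=\B(x,n^{-1/2})$ there is a holomorphic frame of $L^n$ in which the weight is bounded independently of $n$. The Bochner-Martinelli formula, after rescaling, gives
$$|u(x)|^2\leq Cn^d\int_\B|u|^2+Cn^{-1}\sup_\B|\dbar v|^2\leq Cn^{-1}b^2.$$
This is the assertion, because $\tau/4\leq-c_0\sqrt n\dist(x,\cdot)$ for some $c_0>0$.
\end{proof}

\subsection{A maximal function}

Let $\nabla$ be the Chern connection of $(L^n,|\cdot|_{n\phi})$ over $\Omega'$. Using the same local frames, the sub-mean inequality and Cauchy's estimate give, for $s\in H^0(X,L^n)$ and $y\in\Sigma'$,
\begin{equation}\label{submean}
\big(|s(y)|+n^{-1/2}|\nabla s(y)|\big)^\beta\leq Cn^d\int_{\B(y,n^{-1/2})}|s|^\beta\,\dd\mu.
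\end{equation}
Define
$$s^*(x):=\sup_{y\in\Sigma'}e^{-{c_0\over2}\sqrt n\dist(x,y)}\big(|s(y)|+n^{-1/2}|\nabla s(y)|\big)\quad\text{and}\quad w_{a,r}(x):=e^{-\dist(x,a)/r}.$$

\begin{lemma}\label{lem-max}
Let $w:=w_{a,r}$ with $R\geq4/c_0$, and let $s\in H^0(X,L^n)$. Then
\begin{equation}\label{max1}
\int w^\kappa(s^*)^\beta\,\dd\mu\leq C\int w^\kappa|s|^\beta\,\dd\mu.
\end{equation}
If $v$ is a Lipschitz section supported in $\Sigma'$ with $|\dbar v|\leq w\,(\sqrt n|s|+|\nabla s|)$, then
\begin{equation}\label{max2}
|v-P_nv|\leq Cw\,s^*\quad\text{on }K.
\end{equation}
\end{lemma}

\begin{proof}
We have $w(x)\leq e^{{c_0\over4}\sqrt n\dist(x,y)}w(y)$ for all $x,y$. Moreover, $|\cdot|_{n\phi}\leq|\cdot|_{n\psi}$ on $K$, with equality on $\Omega'$. Hence \eqref{max2} follows from Lemma \ref{lem-agmon}.

Let $\Sigma_n$ be the $n^{-1/2}$-neighborhood of $\Sigma'$. By \eqref{submean} and $\kappa\leq\beta$,
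$$w(x)^\kappa s^*(x)^\beta\leq Cn^d\int_{\Sigma_n}e^{-{c_0\beta\over4}\sqrt n\dist(x,y)}\,w(y)^\kappa|s(y)|^\beta\,\dd\mu(y).$$
For $y\in\Sigma_n$, the integral of $n^de^{-{c_0\beta\over4}\sqrt n\dist(x,y)}$ against $\dd\mu(x)$ is bounded. Indeed, $\mu$ has bounded density on $\Omega'$, and outside $\Omega'$ the integrand is at most $n^de^{-c\sqrt n}$. Fubini's theorem gives \eqref{max1}.
\end{proof}

\section{Comparison of determinants and local law}\label{sec3}

For a finite positive measure $\nu$ on $K$, put $Z(\nu):=\int|\det S_n|^\beta\,\dd\nu^{\otimes N}$. Then $\E e^{\oN(g)}=Z(e^g\mu)/Z(\mu)$.

\begin{lemma}\label{lem-mono}
Let $A$ be an endomorphism of $H^0(X,L^n)$ such that $\int|As|^\beta\dd\nu_1\leq\int|s|^\beta\dd\nu_2$ for all $s$. Then $|\det A|^\beta Z(\nu_1)\leq Z(\nu_2)$.
\end{lemma}

\begin{proof}
For $0\leq k\leq N$, consider the determinant whose $j$-th column is $(As_i(x_j))_i$ for $j\leq k$ and $(s_i(x_j))_i$ for $j>k$. Let $I_k$ be the integral of the $\beta$-th power of its norm against $\nu_1^{\otimes k}\otimes\nu_2^{\otimes(N-k)}$. Fix all variables except $x_k$ and expand along the $k$-th column. The determinants defining $I_k$ and $I_{k-1}$ become $As(x_k)$ and $s(x_k)$ for one and the same section $s$. Hence $I_k\leq I_{k-1}$. Finally, $I_N=|\det A|^\beta Z(\nu_1)$ and $I_0=Z(\nu_2)$.
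\end{proof}

\begin{lemma}\label{lem-step}
Let $w:=w_{a,r}$ with $R\geq\max(1,4/c_0)$. If $g$ is a real Lipschitz function supported in $\Sigma'$ with $|g|\leq M$ and $|\dd g|\leq Mw/r$, then
$$\log\E e^{\oN(g)}\leq\Tr T_g+\log\E\exp\big(CR^{-\kappa}\oN(w^\kappa)\big).$$
\end{lemma}

\begin{proof}
Let $As:=P_n(e^{-g/\beta}s)$. Applying \eqref{max2} to a multiple of $v:=(e^{-g/\beta}-1)s$ gives
$$e^{g/\beta}|As|\leq|s|+CR^{-1}w\,s^*\quad\text{on }K.$$
For $x,y\geq0$ and $0\leq\vep\leq1$, one has $(x+\vep y)^\beta\leq x^\beta+C\vep^\kappa(x^\beta+y^\beta)$. We use this with $\vep=w/R$, integrate, and apply \eqref{max1}. The result is
$$\int|As|^\beta e^g\,\dd\mu\leq\int|s|^\beta\exp\big(CR^{-\kappa}w^\kappa\big)\,\dd\mu.$$
By Lemma \ref{lem-mono}, it remains to check that $\beta\log\det A\geq-\Tr T_g$. The operator $A$ is positive and self-adjoint in $L^2(\nu_\psi,n\psi)$. For an orthonormal basis of eigenvectors $e_i$, Jensen's inequality gives
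$$\log\langle Ae_i,e_i\rangle=\log\int e^{-g/\beta}|e_i|_{n\psi}^2\,\dd\nu_\psi\geq-{1\over\beta}\langle T_ge_i,e_i\rangle.$$
We conclude by summing over $i$.
\end{proof}

\begin{lemma}\label{lem-density}
For $a\in\Sigma$ and all $r\geq n^{-1/2}$, we have
$$\E\oN(w_{a,r})\leq\Lambda(r):=\log\E e^{\oN(w_{a,r})}\leq CR^{2d}.$$
Moreover, $\E\oN(g)\leq Cn^d\int g\,\dd\mu$ for every Borel function $g\geq0$ vanishing outside $\Sigma$.
\end{lemma}

\begin{proof}
The first inequality is Jensen's. The function $\Lambda$ is non-decreasing and at most $N$, so the second inequality holds for $r\geq1$.

Let $r\leq1$, $w:=w_{a,r}$ and $\lambda:=2/\kappa$, so that $w^\kappa\leq w_{a,\lambda r}$. We apply Lemma \ref{lem-step} to $g:=\chi w$. We have $\Tr T_g\leq CR^{2d}$, and $\oN(w)\leq\oN(g)+Ne^{-c/r}\leq\oN(g)+CR^{2d}$. Choose a constant $R_1$ so large that the factor $CR^{-\kappa}$ in Lemma \ref{lem-step} is at most ${1\over2}\lambda^{-2d}$ for $R\geq R_1$. H\"older's inequality then gives
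$$\Lambda(r)\leq CR^{2d}+{\textstyle{1\over2}}\lambda^{-2d}\Lambda(\lambda r)\quad\text{for }R_1\leq R\leq\sqrt n.$$
Thus the finite number $\Lambda^*:=\sup_{R\geq R_1}\Lambda(r)/R^{2d}$ satisfies $\Lambda^*\leq C+\Lambda^*/2$, and it is bounded. The range $1\leq R\leq R_1$ follows by monotonicity.

For the last assertion, apply \eqref{submean} to $\det S_n$ as a section in the variable $x_1$, and integrate in the other variables. The density of the measure $g\mapsto\E\oN(g)$ with respect to $\mu$ at $y\in\Sigma$ is then at most $Cn^d\,\E\oN(\mathbf 1_{\B(y,n^{-1/2})})$. The last expectation is bounded, by the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Since $w_{a,r}\geq e^{-1}$ on the support of $g$, Lemma \ref{lem-step} applies to $\pm g$. For $R$ large, H\"older's inequality and Lemma \ref{lem-density} give
$$\log\E e^{\pm\oN(g)}\leq\pm\Tr T_g+CR^{-\kappa}\Lambda(r/\kappa)\leq\pm\Tr T_g+CR^{2d-\kappa}.$$
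The error term in \eqref{trace} is $O(R^{2d}/n)=O(R^{2d-2})$, and $\omega_\psi=\omega_\phi$ on $\Sigma$. We finish with the inequality $e^{|x|}\leq e^x+e^{-x}$.
\end{proof}

\section{Lower bound of the variance}\label{sec4}

In this section $\beta>0$ is arbitrary, $f\in\Tc(\Sigma,M,r)$, $R$ is large, and $\sigma:=\sigma_n(f)$. In local coordinates and frames over $\Omega'$, write $|s|_{n\phi}=|s|e^{-n\varphi}$, so that $\omega_\phi=\ddc\varphi$, and let $\varrho$ be the density of $\mu$. Define a $(1,0)$-vector field $\xi=\xi^p\partial_p$, supported in $\Sigma$, by
\begin{equation}\label{def-xi}
\beta n\,\varphi_{p\bar q}\,\xi^p=f_{\bar q},
\end{equation}
and put
$$\dv\xi:=\partial_p\xi^p+\xi^p\partial_p\log\varrho,\qquad\gamma:=\xi f=\beta n\,\varphi_{p\bar q}\,\xi^p\bar\xi^q\geq0,\qquad\Gamma:=\oN(\gamma).$$
The bounds on $f$ give
\begin{equation}\label{size-xi}
|\xi|+|\dbar\xi|+|\dv\xi|+\gamma+r|\dd\gamma|\leq CR^{-2}.
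\end{equation}
Since $\beta n\,\gamma\,\omega_\phi^d=d\cdot\dd f\wedge\dc f\wedge\omega_\phi^{d-1}$, we have ${n^d\over d!}\int\gamma\,\omega_\phi^d=\sigma^2$. Theorem \ref{thm4}, applied to $R^2\gamma$, yields
\begin{equation}\label{Gamma}
\E|\Gamma-\sigma^2|\leq CR^{-\kappa}\sigma^2.
\end{equation}

\begin{lemma}\label{lem-stein}
On any probability space, let $F$ and $\Gamma$ be bounded real random variables, and let $Y$ be an integrable complex one. Suppose that $\E[Yu(F)]=-\E[\Gamma u'(F)]$ for all $u\in\mathscr C^1(\R)$. Then for every $\sigma>0$, the total variation distance between the law of $(F-\E F)/\sigma$ and the standard Gaussian law is at most
$$2\sigma^{-1}\,\E|F-\E F+Y|+2\sigma^{-2}\,\E|\Gamma-\sigma^2|.$$
\end{lemma}

\begin{proof}
Let $g:\R\to[0,1]$ be continuous and let $\bar g$ be its Gaussian mean. Stein's equation $u'(x)-xu(x)=g(x)-\bar g$ has a $\mathscr C^1$ solution with $|u|\leq2$ and $|u'|\leq2$, see \cite[Theorem 3.3.1]{np}. With $G:=(F-\E F)/\sigma$, the hypothesis gives
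$$\E g(G)-\bar g=\E\big[(1-\sigma^{-2}\Gamma)\,u'(G)\big]-\sigma^{-1}\E\big[(F-\E F+Y)\,u(G)\big].$$
It suffices to take the supremum over $g$.
\end{proof}

The following result says that the variance is never asymptotically smaller than $\sigma^2$, and that asymptotic equality forces the Gaussian law.

\begin{proposition}\label{prop-lower}
There is a constant $C_1>0$ such that
$$\Def(f):=\Var\oN(f)-\E\Gamma+C_1R^{2d-4}\geq0\qquad\text{and}\qquad\Delta_n(f)\leq{2\sqrt{\Def(f)}\over\sigma}+CR^{-\kappa}.$$
In particular, $\Var\oN(f)\geq(1-CR^{-\kappa})\,\sigma^2$.
\end{proposition}

\begin{proof}
For $\vep>0$, put $W:={\beta\over2}\log(|\det S_n|_{n\phi}^2+\vep)$. Let $\E_\vep$ and $\Var_\vep$ refer to the probability measure proportional to $e^W\mu^{\otimes N}$. Denote by $\xi_j$ the field $\xi$ acting on the variable $x_j$, and set
$$Y_\vep:=\oN(\dv\xi)+\sum_j\xi_jW.$$
Let $G$ be continuous on $X^N$, with continuous derivatives in the variables lying in $\Omega'$. Integration by parts in each variable gives
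\begin{equation}\label{ward}
\E_\vep[Y_\vep G]=-\E_\vep\Big[\sum_j\xi_jG\Big].
\end{equation}

Consider the vector field $\zeta:=\bar\xi^q(\partial_{\bar q}\xi^p)\partial_p$. Apply \eqref{ward} to $G=\overline{Y_\vep}$ and take conjugates. We get
$$\E_\vep|Y_\vep|^2=-\E_\vep\Big[\oN(\bar\xi\dv\xi)+\sum_j\zeta_jW+\sum_{j,k}\xi^p(x_j)\,\bar\xi^q(x_k)\,{\partial^2W\over\partial x_j^p\,\partial\b{x}_k^q}\Big],$$
where $\b{x}_k^q$ denotes the conjugate of the coordinate $x_k^q$. Another integration by parts gives $-\E_\vep[\sum\zeta_jW]=\E_\vep\oN(\dv\zeta)$. Next, a direct computation shows that
$$\eta:=\dv\zeta-\bar\xi\dv\xi=(\partial_p\bar\xi^q)(\partial_{\bar q}\xi^p)-(\log\varrho)_{p\bar q}\,\xi^p\bar\xi^q.$$
So $|\eta|\leq CR^{-4}$ by \eqref{size-xi}, and Lemma \ref{lem-density} gives $\E\oN(|\eta|)\leq C_1R^{2d-4}$.

For the third term, freeze the variables outside $\Omega'$. In the remaining variables, $\det S_n$ is locally a holomorphic function $V$, and
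$$W={\beta\over2}\log\Big(|V|^2+\vep e^{2n\sum\varphi(x_j)}\Big)-\beta n\sum\varphi(x_j)$$
up to a constant, after absorbing the frozen weights in $V$. The first summand is plurisubharmonic. So the double sum above is at least $-\Gamma$, and
$$\E_\vep|Y_\vep|^2\leq\E_\vep\Gamma+\E_\vep\oN(|\eta|).$$

Let $F:=\oN(f)$. By \eqref{ward}, we have $\E_\vep[Y_\vep u(F)]=-\E_\vep[\Gamma u'(F)]$ for $u\in\mathscr C^1(\R)$. Taking $u(x)=x-\E_\vep F$, we deduce that
$$0\leq\E_\vep|F-\E_\vep F+Y_\vep|^2\leq\Var_\vep F-\E_\vep\Gamma+\E_\vep\oN(|\eta|).$$
Insert this bound in Lemma \ref{lem-stein}. The resulting inequality no longer involves $Y_\vep$, and we let $\vep\to0$. The densities converge uniformly, and the total variation distance is lower semi-continuous under weak convergence. Together with \eqref{Gamma}, this proves the first two assertions. The last one follows from $\Def(f)\geq0$ and \eqref{Gamma}.
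\end{proof}

\section{Upper bound of the variance}\label{sec5}

\begin{proposition}\label{prop-upper}
Assume that $0<\beta\leq2$ and $\Omega=X$. There is $C_2>0$ such that for every smooth real function $f$, with $\Gamma$ defined as in Section \ref{sec4},
$$\Var\oN(f)\leq{\beta n\over\beta n-C_2}\,\E\Gamma.$$
\end{proposition}

\begin{proof}
Write $V:=\det S_n$ and $F:=\oN(f)$. On the line bundle $(L^n)^{\boxtimes N}$ over $X^N$, consider the singular metric $|\cdot|_{n\phi}^2\,|V|_{n\phi}^{\beta-2}$. Its local weight is
$$\Psi=(2-\beta)\log|V|+\beta n\sum_j\varphi(x_j),$$
where $|V|$ is now the modulus in a local frame. The first term is plurisubharmonic because $\beta\leq2$. Choose $C_2$ with $((\log\varrho)_{p\bar q})\leq C_2(\varphi_{p\bar q})$ on $X$. Then \eqref{hormander} applies on $X^N$, with the volume form $\mu^{\otimes N}$, the product of the metrics $(\varphi_{p\bar q})$, and $\lambda=\beta n-C_2$. For this metric, $|\dbar F|^2=\beta n\Gamma$. We obtain a section $u$ with $\dbar u=V\dbar F$ and
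$$\int|u|_{n\phi}^2\,|V|_{n\phi}^{\beta-2}\,\dd\mu^{\otimes N}\leq{\beta n\over\beta n-C_2}\,Z_n\,\E\Gamma.$$

The norm on the left is invariant under permutations of the variables, and $V\dbar F$ is alternating. Replacing $u$ by its alternating part, we may assume that $u$ is alternating. Then $FV-u$ is an alternating holomorphic section, that is, an element of $\bigwedge^NH^0(X,L^n)=\C V$. Hence $u=(F-b)V$ for a constant $b$. The left-hand side above equals $Z_n\,\E|F-b|^2$, which is at least $Z_n\Var F$.
\end{proof}

\section{Trace formula and Minkowski inequality}\label{sec6}

\subsection{Trace formula}

In this subsection, $\beta>1$. Fix a Borel frame of $L^n$ which is unitary for $|\cdot|_{n\phi}$, so that sections become bounded Borel functions. Write $V:=\det S_n$. For a configuration $(x_1,\dots,x_N)$, define the Lagrange sections
$$\ell_j:=V(x_1,\dots,x_{j-1},\,\cdot\,,x_{j+1},\dots,x_N)\in H^0(X,L^n).$$
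Let $\Theta$ be a linear map from $H^0(X,L^n)$ to continuous sections of $L^n$. We put
$$\bT(\Theta):={1\over V}\sum_j(\Theta\ell_j)(x_j)\qquad\text{and}\qquad B(\Theta):={N\over Z_n}\int|(\Theta\ell_1)(x_1)|^\beta\,\dd\mu^{\otimes N}.$$
The random variable $\bT(\Theta)$ is defined almost surely and belongs to $L^\beta(\PP_n)$. Expanding the determinant by columns shows that
\begin{equation}\label{log-der}
\bT(\Theta)={1\over V}\,{\partial\over\partial\tau}\Big|_{\tau=0}\det\big(s_i(x_j)+\tau\,\Theta s_i(x_j)\big).
\end{equation}
In particular, $\bT(\Theta)=\Tr\Theta$ when $\Theta$ takes values in $H^0(X,L^n)$.

Let $f$ and $\xi$ be as in Section \ref{sec4}. The lower bound on $Q(f)$ is not needed in this subsection. Since $\beta>1$, the function $|V|^\beta$ is $\mathscr C^1$ in the variables lying in $\Omega'$, and its derivatives vanish where $V=0$. So \eqref{ward} holds with $\vep=0$ for the integrable variable
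$$Y:=\oN(\dv\xi)+{\beta\over2}\,\bT(\nabla_\xi).$$
In particular, $\E Y=0$. Consider the operators
$$\oD s:=fs+{\beta\over2}\nabla_\xi s\qquad\text{and}\qquad\Theta_fs:=(\dv\xi)\,s+\oD s-P_n\oD s.$$

\begin{lemma}\label{lem-trace}
We have $\oN(f)+Y=\Tr(P_n\oD)+\bT(\Theta_f)$ and $B(\Theta_f)\leq CR^{2d-2\beta}$.
\end{lemma}

\begin{proof}
If $\Theta$ is the multiplication by a function $g$, then $\bT(\Theta)=\oN(g)$. The identity follows from the linearity of $\bT$ and the remark after \eqref{log-der}.

Locally, $\nabla_ps=\partial_ps-2n\varphi_ps$. For holomorphic $s$, the choice \eqref{def-xi} of $\xi$ produces the cancellation
$$\partial_{\bar q}(\oD s)=f_{\bar q}\,s-\beta n\,\varphi_{p\bar q}\,\xi^ps+{\beta\over2}(\partial_{\bar q}\xi^p)\nabla_ps={\beta\over2}(\partial_{\bar q}\xi^p)\nabla_ps.$$
Let $w:=w_{a,r}$, which is at least $e^{-1}$ on the support of $f$. By \eqref{size-xi} and \eqref{max2}, we get $|\Theta_fs|\leq CR^{-2}ws^*$ on $K$. Since $w^\beta\leq w$ and $\kappa=1$, inequality \eqref{max1} gives
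$$\int|\Theta_fs|^\beta\,\dd\mu\leq CR^{-2\beta}\int w|s|^\beta\,\dd\mu.$$
Take $s=\ell_1$ and integrate in $x_2,\dots,x_N$. We obtain $B(\Theta_f)\leq CR^{-2\beta}\,\E\oN(w)$, and we conclude by Lemma \ref{lem-density}.
\end{proof}

\begin{lemma}\label{lem-mean}
Let $\beta>0$ be arbitrary. If $f$ is smooth, real, supported in $\Sigma$ and $\|f\|_{\mathscr C^2}\leq M$, then
$$\Big|\E\oN(f)-{n^d\over d!}\int_Xf\,\omega_\phi^d\Big|\leq Cn^{d-\theta}.$$
\end{lemma}

\begin{proof}
For $\beta\leq1$, this follows from Theorem \ref{thm4} with $r=1$. Let $\beta>1$, and use Lemma \ref{lem-trace} with $r=1$. By symmetry and H\"older's inequality,
$$\E|\bT(\Theta_f)|\leq N\big(B(\Theta_f)/N\big)^{1/\beta}\leq Cn^{d-1}.$$
Moreover,
$$\Tr(P_n\nabla_\xi)=\int\xi\rho_n\,\dd\nu_\psi=O(n^{d-1}).$$
Here we integrated by parts and used that the divergence of $\xi$ for $\nu_\psi$ is $O(1/n)$. Since $\E Y=0$, we get $\E\oN(f)=\Tr T_f+O(n^{d-1})$, and \eqref{trace} finishes the proof.
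\end{proof}

\subsection{Minkowski inequality}

For finite positive measures $\pi_1,\dots,\pi_N$ with compact support in $\C^N$, define
$$\oZ(\pi_1,\dots,\pi_N):=\int|\det(v_1,\dots,v_N)|^\beta\,\dd\pi_1(v_1)\cdots\dd\pi_N(v_N),$$
and write $\oZ(\pi):=\oZ(\pi,\dots,\pi)$.

We need the following theorem of Anari-Liu-Oveis Gharan-Vinzant \cite{alov}, see also Br\"and\'en-Huh \cite{bh}. If a homogeneous multi-affine polynomial $\sum c_Iz^I$ with $c_I\geq0$ is strongly log-concave, then so is $\sum c_I^\alpha z^I$ for $0<\alpha\leq1$. We also use two facts from the same references. A homogeneous stable polynomial with non-negative coefficients is strongly log-concave, and a strongly log-concave polynomial is log-concave on the positive orthant.

\begin{lemma}\label{lem-mink}
If $0<\beta\leq2$ and $\oZ(\pi)>0$, then for every $\pi'$,
$${\oZ(\pi')\over\oZ(\pi)}\leq\Big({\oZ(\pi',\pi,\dots,\pi)\over\oZ(\pi)}\Big)^N.$$
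\end{lemma}

\begin{proof}
By weak approximation, we may assume that $\pi=\sum z_i\delta_{v_i}$ and $\pi'=\sum z_i'\delta_{v_i}$ are finite sums with positive coefficients. Then $\oZ(\pi)=N!\,\mathcal P(z)$, where
$$\mathcal P(z):=\sum_{|I|=N}|\det(v_i)_{i\in I}|^\beta z^I.$$
For $\beta=2$, this polynomial is $\det(\sum z_iv_iv_i^*)$, which is stable. So $\mathcal P$ is log-concave on the positive orthant for all $0<\beta\leq2$.

Let $b:=\oZ(\pi',\pi,\dots,\pi)/\oZ(\pi)$, which equals $\langle\nabla\mathcal P(z),z'\rangle/(N\mathcal P(z))$. By concavity and Euler's identity,
$$\log\mathcal P(z'/b)-\log\mathcal P(z)\leq{\langle\nabla\mathcal P(z),z'/b-z\rangle\over\mathcal P(z)}=0.$$
By homogeneity, $\mathcal P(z')\leq b^N\mathcal P(z)$.
\end{proof}

The next estimate shows that the $N$ terms of $\bT(\Theta)$ cancel as well as independent variables do. It holds for an arbitrary measure $\mu$.

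\begin{proposition}\label{prop-moment}
If $1<\beta\leq2$, then $\E|\bT(\Theta)-\E\bT(\Theta)|^\beta\leq C_\beta\,B(\Theta)$, where $C_\beta$ depends only on $\beta$.
\end{proposition}

\begin{proof}
Write $\bT:=\bT(\Theta)$ and $B:=B(\Theta)$. We may assume that $B>0$, since otherwise $\bT=0$ almost surely. For $\tau\in\C$, let $\pi_\tau$ be the image of $\mu$ under the map $x\mapsto(s_i(x)+\tau\,\Theta s_i(x))_i$. Then $\oZ(\pi_0)=Z_n$ and
$$\oZ(\pi_\tau,\pi_0,\dots,\pi_0)=\int\big|V+\tau\,(\Theta\ell_1)(x_1)\big|^\beta\,\dd\mu^{\otimes N}.$$
The gradient of $|z|^\beta$ is $(\beta-1)$-H\"older on $\C$. Hence for all $z,z'\in\C$,
$$|z+z'|^\beta\leq|z|^\beta+\beta|z|^{\beta-2}\re(\bar zz')+C|z'|^\beta,$$
where the middle term is $0$ if $z=0$. By the symmetry of $\PP_n$, it follows that
$${\oZ(\pi_\tau,\pi_0,\dots,\pi_0)\over Z_n}\leq1+{\beta\re(\tau\E\bT)+C|\tau|^\beta B\over N}.$$

Consider the random entire function
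$$D(\tau):=e^{-\tau\E\bT}\,V^{-1}\det\big(s_i(x_j)+\tau\,\Theta s_i(x_j)\big).$$
The last inequality and Lemma \ref{lem-mink} give
$$\E|D(\tau)|^\beta\leq e^{-\beta\re(\tau\E\bT)}\,{\oZ(\pi_\tau)\over Z_n}\leq e^{C|\tau|^\beta B}.$$
By \eqref{log-der}, $D'(0)=\bT-\E\bT$. Cauchy's formula on the circle $|\tau|=B^{-1/\beta}$ and Jensen's inequality bound $|D'(0)|^\beta$ by $B$ times the mean of $|D|^\beta$ on this circle. Taking expectations, we obtain $\E|D'(0)|^\beta\leq e^CB$.
\end{proof}

\section{Proof of the main theorems}

Theorem \ref{thm4} was proved in Section \ref{sec3}. We treat the other three starting from the last one.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\Sigma$ be the union of the supports of the $f_i$, and let $\chi,\psi,\Omega'$ be as in Section \ref{sec2}. Put $\psi_t:=\psi+\sum t_if_i$. For $t\in[-\delta_0,\delta_0]^m$ with $\delta_0\leq1$ small, $\omega_{\psi_t}$ is uniformly positive, $\psi_t\leq\phi_t$ on $K$, and $\psi_t=\phi_t$ on $\Omega'$. So all the previous results apply to $(K,\phi_t,\mu)$ with constants independent of $t$. We indicate this weighted subset by an index $t$.

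Let $E$ be the span of the $f_i$, with the Euclidean norm $\|\cdot\|$ for which they are orthonormal. Its unit sphere is contained in $\Tc(\Sigma,M,1)$ for some $M$ independent of $t$. Write $\Gamma_f$ for the variable $\Gamma$ associated with $f$ and $\phi_t$. The expression
$$q_t(f):=n^{1-d}\big(\Var_t\oN(f)-\E_t\Gamma_f\big)+C_1n^{-1}\|f\|^2$$
is a quadratic form on $E$. By Proposition \ref{prop-lower} with $R=\sqrt n$, it is non-negative, so it is bounded on the unit sphere by its trace. The same proposition gives
\begin{equation}\label{Delta-q}
\Delta_{n,t}^2\leq C\sum_iq_t(f_i)+Cn^{-\kappa}.
\end{equation}

Fix $i$. Differentiating the density of the beta-ensemble, and using Stokes' formula, we find
$${\partial\over\partial t_i}\E_t\oN(f_i)=-\beta n\Var_t\oN(f_i)\qquad\text{and}\qquad{\partial\over\partial t_i}\,{n^d\over d!}\int f_i\,\omega_{\phi_t}^d=-\beta n\,\sigma_{n,t}(f_i)^2.$$
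By Lemma \ref{lem-mean}, the two functions being differentiated differ by $O(n^{d-\theta})$. Therefore,
$$\int_{-\delta}^\delta\big(\Var_t\oN(f_i)-\sigma_{n,t}(f_i)^2\big)\,\dd t_i=O(n^{d-1-\theta}).$$
Lemma \ref{lem-mean}, applied to $n\gamma$, also gives $\E_t\Gamma_{f_i}=\sigma_{n,t}(f_i)^2+O(n^{d-1-\theta})$. It follows that $\int_{-\delta}^\delta q_t(f_i)\,\dd t_i\leq Cn^{-\theta}$. Since $\theta\leq\kappa$, the first assertion follows from \eqref{Delta-q} and Fubini's theorem.

Now take $\delta=\delta_0$. The series
$$\sum_nn^{\theta-1}(\log n)^{-3/2}\,\Delta_{n,t}^2$$
is integrable in $t$, so it converges for almost every $t$. For such a $t$, let $J$ be the set of integers $n$ with $\Delta_{n,t}^2>(\log n)^{-1/2}$. Then $\sum_{n\in J}n^{\theta-1}(\log n)^{-2}<\infty$. The terms decrease with $n$, so $J$ has $O(T^{1-\theta}\log^2T)$ elements below $T$. Outside $J$, we have $\Delta_{n,t}\to0$.
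\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here $\beta>1$, so Section \ref{sec6} applies. Since $\E Y=0$, Lemma \ref{lem-trace} gives
$$\oN(f)-\E\oN(f)+Y=\bT(\Theta_f)-\E\bT(\Theta_f).$$
By Proposition \ref{prop-moment} and Lemma \ref{lem-trace}, the $L^1$-norm of this variable is at most $CR^{2d/\beta-2}$. By \eqref{ward} with $\vep=0$, the variables $\oN(f)$, $\Gamma$ and $Y$ satisfy the hypothesis of Lemma \ref{lem-stein}. Using \eqref{Gamma} and $\sigma_n(f)\geq cR^{d-1}$, we obtain
$$\Delta_n(f)\leq CR^{2d/\beta-d-1}+CR^{-1}.$$
As $\beta\leq2$, the first term dominates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{Gamma}, we have $\E\Gamma\leq CR^{2d-2}$. Proposition \ref{prop-upper} and $n\geq R^2$ then give
$$0\leq\Def(f)\leq Cn^{-1}\E\Gamma+C_1R^{2d-4}\leq CR^{2d-4}.$$
This and \eqref{Gamma} prove the estimate on the variance. Proposition \ref{prop-lower} gives $\Delta_n(f)\leq CR^{-1}+CR^{-\kappa}$, which completes the first assertion.

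For the second one, Proposition \ref{prop-upper} and the last assertion of Lemma \ref{lem-density} show that
$$\Var\oN(f)\leq Cn^{d-1}Q(f)$$
for every smooth real $f$, with $C$ independent of $f$ and $n$. The one-point marginal of $\PP_n$ has bounded density, so this inequality extends to $W^{1,2}(X)$ by density.

Given $f\in W^{1,2}(X)$, take smooth functions $f_k$ converging to $f$ in $W^{1,2}(X)$. The normalized centered statistics of $f_k$ and $f$ differ in $L^2(\PP_n)$ by at most $CQ(f-f_k)^{1/2}$, uniformly in $n$. The convergence in law holds for each $f_k$, and $Q(f_k)\to Q(f)$. So it also holds for $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $f$ is not constant. The left-hand side is $\Phi(1)$, where $\Phi(t):=\log\E e^{t\oN(f)}$. We have $\Phi(0)=0$ and $\Phi'(0)=\E\oN(f)$. Moreover, $\Phi''(t)$ is the variance of $\oN(f)$ when $\mu$ is replaced by the probability measure proportional to $e^{tf}\mu$. Theorem \ref{thm1} with $r=1$ holds uniformly for these measures when $0\leq t\leq1$, and $\sigma_n(f)$ does not depend on $t$. Hence $\Phi''(t)=n^{d-1}Q(f)/\beta+O(n^{d-1-\kappa/2})$, and Taylor's formula gives the result.
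\end{proof}

\end{document}
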